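# The Limit on Parallelism in Coordinate Descent Holds for Every Algorithm: Polyak–Łojasiewicz Lower Bounds in Polylogarithmic Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asynchronous stochastic coordinate descent achieves linear speedup on up to $\Theta(\sqrt n L_{\max}/L_{\overline{\rm res}})$ processors, and this is tight for that one algorithm. We show that on functions satisfying the Polyak–Łojasiewicz (PL) inequality it is tight for every algorithm, up to logarithmic factors. More precisely, we determine the parallel complexity of minimizing such functions from partial derivatives, for every number of processors.

The proof rests on a lower bound of independent interest. Gradient descent is optimal for finding stationary points, up to a constant factor, already in dimension $O(\log^2(1/\varepsilon))$. This holds against randomized algorithms that make polynomially many queries per round. To our knowledge, earlier proofs needed dimension polynomial in $1/\varepsilon$.

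## 1 Introduction

We study the approximate minimization of a smooth function $f:\mathbb R^n\to\mathbb R$ by $p$ processors, each of which evaluates one partial derivative at a time. The standard sequential method is stochastic coordinate descent. Its linear convergence comes from the PL inequality
$$\|\nabla f(x)\|^2\ge 2\mu\,(f(x)-f^*),$$
which holds for all strongly convex functions and for many non-convex ones [12].

Cheung, Cole and Tao [7] analyzed the asynchronous version, SACD. They proved that it has linear speedup when each update overlaps $O(\sqrt n L_{\max}/L_{\overline{\rm res}})$ others. Their theorem is stated for convex $f$, but its proof invokes that convexity only in a progress lemma which, in the smooth case, follows from the PL inequality. In [8] they showed that SACD can diverge beyond this bound. On dense problems the bound is $O(1)$, so it promises no speedup at all.

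The divergence is a fact about one update rule. It leaves open whether synchronization, momentum, line searches or speculation could do better. So we ask:

> *How much speedup can any parallel algorithm obtain over stochastic coordinate descent?*

For PL functions, the answer is the bound of [7].

**Theorem 1 (Informal).** *Up to logarithmic factors, the number of rounds that $p$ processors need to reduce $f-f^*$ by a factor $\varepsilon$ is*
$$\Big(\frac{nL_{\max}}{p}+\sqrt n\,L_{\overline{\rm res}}\Big)\frac{\ln(1/\varepsilon)}{\mu}.$$
*Hence the best possible speedup is $\min\{p,\ \sqrt n L_{\max}/L_{\overline{\rm res}}\}$, up to logarithmic factors. On dense problems, polynomially many processors give at most a polylogarithmic speedup.*

Our hard functions are non-convex, and they have to be. On strongly convex functions, Nesterov's accelerated method with $n$ processors beats this lower bound. Thus any substantial improvement on the parallelism in [7] must use more about $f$ than the PL inequality. We do not determine the limit for convex functions.

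**The Obstacle in Prior Work.** Known lower bounds of order $T$ for non-convex minimization hide a chain of $T$ orthogonal directions. They therefore need dimension at least $T$, and their Hessians can have rank of order $T$. Theorem 1 needs a chain that may be far longer than $n$, and Hessian entries that are about $n$ times smaller than the Hessian's norm. We obtain both by building a hard function of only polylogarithmically many variables and spreading each variable over many coordinates.

| Lower bound | Algorithms covered | Functions | Dimension for $T$ rounds |
|---|---|---|---|
| Cheung, Cole and Tao [8] | SACD only | convex quadratic | not applicable |
| Carmon et al. [6] | sequential | smooth | $\mathrm{poly}(T)$ |
| Yue, Fang and Lin [18] | sequential | PL | $\mathrm{poly}(T)$ |
| Zhou et al. [19] | parallel | smooth | $\mathrm{poly}(T)$ |
| **This paper** | parallel, randomized | PL | $O(\log T\cdot\log(pT))$ |

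**Related Work.** Linear speedup for parallel coordinate descent was shown in [3, 15] for synchronous updates, and in [13, 7] for asynchronous ones. Cole and Tao [9] combined asynchrony with acceleration on convex functions.

The role of the dimension in finding stationary points has been studied since Vavasis [16], who improved on gradient descent in every fixed dimension. Bubeck and Mikulincer [5] gave faster algorithms on the cube, and Hollender and Zampetakis [10] settled the two-dimensional unconstrained case. These results left an exponential gap between the dimensions in which gradient descent is known to be improvable and those in which it is known to be optimal. Corollary 4 lowers the latter to $O(\log^2(1/\varepsilon))$.

We borrow three standard devices. Hiding random directions from parallel queries goes back to Nemirovski [14], and our form of the argument is close to [17, 4]. Long hidden paths in few dimensions appear in lower bounds for local search [1, 11]. Repeating a hard instance at smaller scales is classical [2].

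**Our Technical Contributions.** The main contribution is a smooth function on which descent must run a binary counter. Bit $j$ is stored as a hidden point in its own block of variables, at distance $\ell_j$ from the origin. Setting the bit takes over the depth, of order $2^j$, gained by the lower bits, which then restart with new hidden points.

Two requirements compete. Holding depth $2^j$ with bounded curvature needs $\ell_j\gg 2^{j/2}$. Walking a distance $\ell_j$ with slope at least 1 uses up depth $\ell_j$, so we need $\ell_j\ll 2^j$. With $\ell_j\approx(3/2)^j$ both costs form convergent series, and the recursion loses only a constant factor overall. The rest of the design ensures that there is no stationary point other than the minimum.

**Organization of the Paper.** Section 2 gives the model and the results. Section 3 proves the upper bound and reduces the lower bounds to a single low-dimensional statement, which Section 4 proves. One smoothness estimate is in the appendix.

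## 2 Model and Main Results

Norms are Euclidean, $e_j$ is the $j$-th unit vector, and $f^*=\min f$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line.

**Definition 1.** Let $L_{jk}$ be the least number such that $|\nabla_kf(x+re_j)-\nabla_kf(x)|\le L_{jk}|r|$ for all $x$ and $r$. The class $\mathcal F$ consists of the continuously differentiable functions $f:\mathbb R^n\to\mathbb R$ that attain their minimum, satisfy the PL inequality with constant $\mu$, and obey
$$\max_{j,k}L_{jk}\le L_{\max},\qquad \max_j\Big(\sum_kL_{jk}^2\Big)^{1/2}\le L_{\overline{\rm res}}.$$
We assume that $\mu\le L_{\max}\le L_{\overline{\rm res}}\le\sqrt nL_{\max}$.

**The Algorithms.** An algorithm starts at $x=0$ and works in rounds. In each round it makes $p$ queries at arbitrary points, which may depend on all earlier answers and on random bits. Computation and communication are free. We use two oracles.

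- A *coordinate query* returns one partial derivative.
- A *local query* returns any information determined by $f$ on arbitrarily small neighborhoods of the point, such as the value and the whole gradient.

Let $\mathcal R(p)$ be the least number of rounds of coordinate queries after which some algorithm outputs $\hat x$ with
$$\mathbb E[f(\hat x)-f^*]\le\varepsilon\,(f(0)-f^*)\qquad\text{for all } f\in\mathcal F.$$
Every asynchronous algorithm has an execution in which the processors run in lock step. Lower bounds on $\mathcal R(p)$ therefore apply to asynchronous algorithms too.

### 2.1 Results

**Theorem 2.** *Let $0<\varepsilon\le 1/10$ and $\Lambda=\ln\big(np\,(L_{\max}/\mu)\ln(1/\varepsilon)\big)$. Then*
$$\mathcal R(p)\le C\Big(\frac{nL_{\max}}{p}+\sqrt n\,L_{\overline{\rm res}}\Big)\frac{\ln(1/\varepsilon)}{\mu}.$$
*If $n\ge C\Lambda^2$ and $L_{\max}/\mu\ge C\Lambda$, then also*
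$$\mathcal R(p)\ge c\Big(\frac{nL_{\max}}{p\,\Lambda^4}+\frac{\sqrt n\,L_{\overline{\rm res}}}{\Lambda^3}\Big)\frac{\ln(1/\varepsilon)}{\mu}.$$
*The second term of the lower bound holds even for local queries.*

In particular, the speedup $\mathcal R(1)/\mathcal R(p)$ is at most $C\Lambda^3\sqrt nL_{\max}/L_{\overline{\rm res}}$. The lower bound comes from the following family of functions.

**Theorem 3.** *There are absolute constants $L_0\ge1\ge c_0>0$ for which the following holds. Let $K\ge32$ be a power of two, let $S,p\ge1$ be integers, and let $d\ge C\log K\cdot\log(pKS)$. There is a distribution on functions $f:\mathbb R^d\to\mathbb R$ with these properties.*

1. *Each $f$ has an $L_0$-Lipschitz gradient, is PL with constant $c_0/K$, and satisfies $f(0)-f^*\le102K$.*
2. *For any algorithm making $p$ local queries per round, with probability at least $0.99$ every point $x$ queried in rounds $t<SK/2$ satisfies*
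$$f(x)-f^*\ge35K\cdot K^{-6(S-1)}.$$
*If $S=1$, these points also satisfy $\|\nabla f(x)\|\ge1$.*

**Corollary 4.** *Let $T=L\Delta/\varepsilon^2\ge C$ and $d\ge C\log T\cdot\log(pT)$. For every algorithm making $p$ local queries per round, there is a function on $\mathbb R^d$ with $L$-Lipschitz gradient and $f(0)-f^*\le\Delta$ on which, with probability at least $0.99$, no point queried in the first $cT$ rounds has $\|\nabla f\|\le\varepsilon$.*

Gradient descent finds such a point in $O(T)$ steps, so the bound is tight.

*Proof.* Let $K$ be the largest power of two strictly below $T/(102L_0)$, and let $S=1$. Replace $f(x)$ by $\frac{\Delta}{102K}f(\sigma x)$, where $\sigma^2=102KL/(L_0\Delta)$. The new gradient is $L$-Lipschitz. A gradient of norm at least 1 becomes one of norm at least $\sqrt{L\Delta/(102L_0K)}>\varepsilon$. ∎

## 3 The Basic Framework

### 3.1 Classical Analysis: The Upper Bound

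This argument is standard, and we include it for completeness. Put $\Gamma=L_{\max}$ and
$$b=\min\Big\{p,\ 1+\Big\lfloor\frac{\sqrt n\,\Gamma}{4L_{\overline{\rm res}}}\Big\rfloor\Big\}.$$
In a round starting at $x_0$, with $g=\nabla f(x_0)$, choose independent uniform coordinates $k_1,\dots,k_b$ and set $x_i=x_{i-1}-g_{k_i}e_{k_i}/\Gamma$. This takes $b$ queries, all at $x_0$.

Smoothness along coordinate $k_i$ gives
$$\mathbb E[f(x_{i-1})-f(x_i)]\ge\frac{\|g\|^2}{2n\Gamma}-\frac{\|g\|\cdot\mathbb E\|\nabla f(x_{i-1})-g\|}{n\Gamma}.$$
Each earlier step changes the gradient by at most $L_{\overline{\rm res}}|g_k|/\Gamma$, and $\mathbb E|g_k|\le\|g\|/\sqrt n$. Hence $\mathbb E\|\nabla f(x_{i-1})-g\|\le\|g\|/4$.

The round therefore lowers $f$ by at least $b\|g\|^2/(4n\Gamma)$ in expectation. By the PL inequality, it multiplies the expected gap by at most $1-b\mu/(2n\Gamma)$. The upper bound in Theorem 2 follows.

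### 3.2 From Few Variables to Many Coordinates

We now deduce the lower bound in Theorem 2 from Theorem 3. Both applications below have $K\le nL_{\max}/\mu$ and
$$S=1+\Big\lfloor\frac{\ln(1/(10\varepsilon))}{6\ln K}\Big\rfloor\ge\frac{c\ln(1/\varepsilon)}{\Lambda}.$$
We may therefore fix one dimension $d=\Theta(\Lambda^2)$, with $d\le n$, that suffices for both. Call a point *bad* if its gap is at least $350\varepsilon K$. By the choice of $S$, the points in part 2 of Theorem 3 are bad. Let $M=\lfloor n/d\rfloor$.

**The second term.** Choose $d$ disjoint groups of $M$ coordinates. Let $U$ be the $d\times n$ matrix whose rows are their indicator vectors divided by $\sqrt M$. Put
$$\hat f(x)=s\,f(Ux),\qquad s=\frac{ML_{\overline{\rm res}}}{L_0\sqrt n}.$$
Every $L_{jk}$ of $\hat f$ is at most $sL_0/M=L_{\overline{\rm res}}/\sqrt n$, so both Lipschitz conditions hold. Since $UU^{\mathsf T}=I$, the function $\hat f$ is PL with constant $sc_0/K$.

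Take $K$ to be the largest power of two with $sc_0/K\ge\mu$. Then $\hat f\in\mathcal F$ and $K\ge c\sqrt nL_{\overline{\rm res}}/(\mu\Lambda^2)\ge32$.

A local query to $\hat f$ is answered by one local query to $f$. Treat the output as a query in one extra round. If there are at most $SK/2-2$ rounds, the expected gap of the output is at least $0.99\cdot350\,\varepsilon Ks$. The initial gap is at most $102Ks$, so the algorithm fails on some function. Thus $\mathcal R(p)\ge SK/4$, which gives the second term.

**The first term.** Put $\hat f=s\sum_{i=1}^Mf_i$, where the $f_i$ are independent samples acting on disjoint blocks of $d$ coordinates, and $s=L_{\max}/(L_0\sqrt d)$. Every $L_{jk}$ is at most $sL_0$, and each row has at most $d$ nonzero entries. So both Lipschitz conditions hold.

Again $\hat f$ is PL with constant $sc_0/K$. The largest admissible power of two satisfies $K\ge cL_{\max}/(\mu\Lambda)\ge32$.

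Suppose the algorithm makes at most $MSK/8$ coordinate queries in all. Then at least $M/2$ blocks receive at most $SK/2-2$ queries.

Fix a block and condition on the other functions. A partial derivative in another block reveals nothing about this one. So the queries to this block, followed by its part of the output, form a sequential algorithm. By Theorem 3, the probability that the block receives at most $SK/2-2$ queries and yet has an output that is not bad is at most $0.01$.

The expected number of blocks with a bad output is therefore at least $0.49M$. The expected gap is at least $0.49\cdot350\,\varepsilon KMs$, while the initial gap is at most $102KMs$. Hence $p\,\mathcal R(p)>MSK/8$, which gives the first term. ∎

## 4 The Hard Function

Write $K=2^J$, so that $J\ge5$. The variables form $J$ *registers* $y_1,\dots,y_J\in\mathbb R^m$, where
$$m=\lceil50\ln(100pS^2K^2)\rceil.$$
If $d>Jm$, the function ignores the remaining variables.

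The proof has three parts. Part 1 builds the counter. Part 2 makes it a PL function and repeats it at smaller scales. Part 3 shows that each round reveals at most one hidden direction.

### 4.1 Part 1: The Counter

We fix three functions.

- Let $\rho(y)=\|y\|$ for $\|y\|\ge1$, and $\rho(y)=(1+\|y\|^2)/2$ otherwise. Then $\rho(y)\ge\max\{\|y\|,1/2\}$. Its gradient is 1-Lipschitz and has norm at most 1.
- Let $h:\mathbb R\to\mathbb R$ be smooth and convex, with $h(s)=0$ for $s\le0$ and $h(s)=s-1/2$ for $s\ge1$. Thus $0\le h'\le1$.
- Let $\varphi:\mathbb R\to[0,1]$ be smooth and non-increasing, equal to 1 on $(-\infty,1/4]$ and to 0 on $[1/2,\infty)$.

The lengths and depths are
$$\ell_j=8(3/2)^j,\qquad\theta_j=102\cdot2^j-12\ell_j-6.$$
They satisfy $\theta_0=0$ and $\theta_j=2\theta_{j-1}+4\ell_j+6$. Also $\theta_{J-1}\ge35K$, because $J\ge5$.

A *counter of level $j$* is a function $F=P-D$ of the first $j$ registers, where $P=\sum_{i\le j}\rho(y_i)$, together with a *terminal point* $z$. At level 0 the domain is a single point and $D=0$.

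A counter of level $j\ge1$ is built from a unit vector $a\in\mathbb R^m$ and two counters of level $j-1$, namely $(F',D',z')$ and $(F'',D'',z'')$. Write a point as $(x,y)$, where $y$ is register $j$. Put $\ell=\ell_j\ge12$, $\Theta=\theta_{j-1}+6$, and
$$\psi(y)=4\ell-4\rho(y-\ell a)-\rho(y),\qquad\chi(y)=\varphi\Big(\frac{\|y-\ell a\|}{\ell}\Big),\qquad\beta(x)=\varphi(\|x-z'\|).$$
Define $z=(z'',(\ell-\tfrac12)a)$ and
$$D(x,y)=(1-\chi)D'(x)+\chi\big(D''(x)+\Theta+2\|y\|-2\langle a,y\rangle\big)+h\big(\psi+6(1-\chi)\beta\big).\tag{1}$$

The last term digs a trench from $y=0$ to $y=\ell a$, inside a cone around $a$. The factor $\beta$ opens its entrance once the first counter has finished. At the far end, $\chi$ replaces the first counter by the second and retains the depth gained.

**Lemma 1.** *Let $v_0=0$ and $v_j=v_{j-1}-\theta_{j-1}-2\ell_j-4$. Every counter of level $j$ has the following properties, where $X$ denotes a point of its domain.*

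- (a) *$0\le D\le\theta_j$. Moreover, $\nabla_{y_i}D=0$ wherever $\|y_i\|>3\ell_i$.*
- (b) *$F(X)=v_j+2\|X-z\|^2$ if $\|X-z\|\le1/2$.*
- (c) *$\|\nabla F(X)\|\ge\min\{1,4\|X-z\|\}$ everywhere.*
- (d) *$\|\nabla D\|\le C(4/3)^j$, and $\nabla F$ is $C$-Lipschitz.*

*Proof.* Part (d) is proved in the appendix. We prove the others by induction on $j$, the case $j=0$ being trivial.

Let $N=\{y:\|y-\ell a\|\le\ell/2\}$. Off $N$ we have $\chi=0$, so
$$F=F'(x)+\rho(y)-h\big(\psi(y)+6\beta(x)\big).\tag{2}$$
On $N$ we have $\ell/2\le\|y\|\le3\ell/2$. Hence $\psi\ge\ell/2\ge1$, and $h$ is in its linear range. Therefore, on $N$,
$$F=(1-\chi)A+\chi B,\tag{3}$$
where
$$A=F'(x)-6\beta(x)+2\|y\|+4\rho(y-\ell a)-4\ell+\tfrac12,$$
$$B=F''(x)-\Theta+2\langle a,y\rangle+4\rho(y-\ell a)-4\ell+\tfrac12.$$
By the inductive hypothesis (a),
$$E:=A-B=\Theta+D''-D'-6\beta+2\big(\|y\|-\langle a,y\rangle\big)\ge0.\tag{4}$$

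*Part (a).* Every term of (1) is nonnegative. Off $N$, we have $D\le\theta_{j-1}+4\ell+6$. On $N$, the angle between $y$ and $a$ is at most $30^\circ$, so $2(\|y\|-\langle a,y\rangle)\le\|y\|$. Also $\psi\le4\ell-\|y\|$. Thus $D\le2\theta_{j-1}+6+4\ell=\theta_j$.

If $\|y\|>3\ell$, then $\chi=0$ and $\psi<-6$, so $D=D'(x)$. If $\|y_i\|>3\ell_i$ for some $i<j$, then $\beta$ vanishes nearby, because register $i$ of $z'$ has norm below $\ell_i$. The claim then follows by induction.

*Part (b).* If $\|y-\ell a\|\le1$, then $\chi=1$. Completing the square in $B$ gives
$$F=F''(x)-\Theta-2\ell+2+2\big\|y-(\ell-\tfrac12)a\big\|^2.\tag{5}$$
This region contains the ball of radius $1/2$ about $z$, so (b) follows by induction.

*Part (c).* If $\|y-\ell a\|\le1$, the claim follows from (5) and induction. Otherwise put $\nu=(y-\ell a)/\|y-\ell a\|$. We show that $\|\nabla F\|\ge1$, in three cases.

**Case 1: $y\in N$.** By (3),
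$$\nabla_yF=(1-\chi)\nabla_yA+\chi\nabla_yB-E\nabla\chi.$$
Each of $\nabla_yA$ and $\nabla_yB$ is $4\nu$ plus a vector of norm 2. By (4), $-E\nabla\chi$ is a nonnegative multiple of $\nu$. Hence $\langle\nabla_yF,\nu\rangle\ge2$.

In the other two cases $y\notin N$, and we put $w=h'(\psi+6\beta)\in[0,1]$.

**Case 2: $y\notin N$ and $\|x-z'\|>1/4$.** By (2), $\nabla_xF=\nabla F'-6w\nabla\beta$. If $\|x-z'\|\ge1/2$, then $\nabla\beta=0$ and induction applies. Otherwise $\nabla F'=4(x-z')$ by (b), and $-\nabla\beta$ is a nonnegative multiple of $x-z'$. In both situations $\|\nabla_xF\|\ge1$.

**Case 3: $y\notin N$ and $\|x-z'\|\le1/4$.** Here $\beta=1$. With $u=\nabla\rho(y)$,
$$\nabla_yF=(1+w)u+4w\nu.$$
If $w=1$, this has norm at least 2.

If $w<1$, then $\psi<-5$. Since $\psi\ge-5$ on the unit ball, $r:=\|y\|>1$ and $u=y/r$. Put $s=\|y-\ell a\|$. From $\psi<0$ we get $\ell<s+r/4$, and so
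$$-2rs\langle u,\nu\rangle=\ell^2-r^2-s^2<rs/2.$$
Thus $\langle u,\nu\rangle>-1/4$, and $\langle\nabla_yF,u\rangle\ge(1+w)-w=1$. ∎

A counter is coercive, and $z$ is its only stationary point. Its minimum is therefore $v_j$. We record that
$$v_{J-1}-v_J\ge35K,\qquad-\theta_J\le v_J\le-35K.\tag{6}$$

### 4.2 Part 2: The PL Inequality and Repetition

From now on $x$ denotes a point of $\mathbb R^{Jm}$. Let $F$ be a counter of level $J$, and write $v=v_J$. We first replace $F$ by a quadratic far from the origin. Put
$$R=4\sqrt J\,\ell_J,\qquad\omega(x)=1-\varphi\Big(\frac{\|x\|}{4R}\Big),\qquad G=(1-\omega)F+2\omega\|x\|^2.$$
Then $G=F$ for $\|x\|\le R$, a region that contains the ball of radius $1/2$ about $z$. Also $G=2\|x\|^2$ for $\|x\|\ge2R$. We will use the estimates $R\sqrt J\le CK$ and $K\le R^2$.

**Lemma 2.** *We have $G\ge F$ and $\min G=v$, and $\nabla G$ is $C$-Lipschitz. If $\|x-z\|\ge1/4$, then*
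$$\|\nabla G(x)\|\ge1\quad\text{and}\quad G(x)-v\le CK\|\nabla G(x)\|^2.$$

*Proof.* For $\|x\|\ge R$ we have $F\le P\le(J+\|x\|^2)/2\le2\|x\|^2$. Hence $G\ge F$ everywhere, and $\min G=G(z)=v$.

For $\|x\|\le2R$ we have $|F|\le J+2R\sqrt J+\theta_J\le CK$. On the annulus $R\le\|x\|\le2R$, the function $2\|x\|^2-F$ is therefore $O(R^2)$, and its gradient is $O(R)$ by Lemma 1(d). The first and second derivatives of $\omega$ are $O(1/R)$ and $O(1/R^2)$. So $\nabla G$ is $C$-Lipschitz.

The two inequalities follow from Lemma 1(c) when $\|x\|\le R$. They are immediate when $\|x\|\ge2R$.

On the annulus, let $y_i$ be the largest register. Then $\|y_i\|\ge\|x\|/\sqrt J\ge4\ell_J$, so $\nabla_{y_i}F=y_i/\|y_i\|$ by Lemma 1(a). The term $(2\|x\|^2-F)\nabla\omega$ is a nonnegative multiple of $x$. Consequently,
$$\|\nabla G\|\ge1-\omega+4\omega\|y_i\|\ge1+3\omega\|y_i\|.$$
On the other hand,
$$G-v\le CK+2\omega\|x\|^2\le CK+4R\sqrt J\,\omega\|y_i\|\le CK\,(1+3\omega\|y_i\|).$$
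Both inequalities follow. ∎

Next we place a small copy of the construction at the terminal point. Let $\delta=K^{-3}$, so that $2R\delta\le1/4$. Define $f_1=G$. For $S\ge2$, take a function $f_{S-1}$ built from other directions, and set
$$f_S(x)=\begin{cases}G(x),&\|x-z\|\ge1/4,\\ v+\delta^2f_{S-1}\big((x-z)/\delta\big),&\|x-z\|\le1/2.\end{cases}\tag{7}$$
Where the two cases overlap, both equal $v+2\|x-z\|^2$. We refer to the $S$ counters used in $f_S$ as its *phases*.

**Lemma 3.** *The function $f_S$ satisfies part 1 of Theorem 3.*

*Proof.* The rescaling in (7) preserves both the Lipschitz constant of the gradient and the PL constant. The minimum is
$$f_S^*=v\,(1+\delta^2+\dots+\delta^{2(S-1)})\ge v-1.$$

Outside the ball of radius $1/4$ about $z$, Lemma 2 gives $f_S-f_S^*\le(CK+1)\|\nabla f_S\|^2$, with a constant independent of $S$. Inside that ball, the PL inequality holds by Lemma 1(b) if $S=1$, and by induction if $S\ge2$.

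Finally, $f_S(0)-f_S^*\le J/2+\theta_J+1\le102K$. ∎

### 4.3 Part 3: Hiding the Directions

A counter of level $j$ uses $2^j-1$ directions, one for each node of a binary tree. Number the nodes recursively: first those of $F'$, then the root, whose direction is $a$, and then those of $F''$. The last node has level 1, and the first register of $z$ is $\ell_1-\frac12$ times its direction.

A point is *blind* to a node of level $i$ with direction $a$ if its register $y_i$ satisfies
$$\langle a,y_i\rangle\le\|y_i\|/5.$$
In that case, for every $\lambda>0$,
$$\|y_i-\lambda a\|^2\ge\|y_i\|^2-\tfrac25\lambda\|y_i\|+\lambda^2\ge\tfrac{24}{25}\lambda^2.\tag{8}$$

**Lemma 4.** *Consider a counter of level $j$ and a point $X$.*

- (a) *If $X$ is blind to the last node, then $\|X-z\|>1/2$.*
- (b) *If $j\ge2$ and $X$ is blind to the root and to the node just before it, then $F=F'+\rho(y_j)$ near $X$.*
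- (c) *Let $1\le t\le2^j-1$. Suppose that two choices of directions agree at nodes $1,\dots,t$, and that under both choices $X$ is blind to all nodes numbered $t$ or more. Then the two counters agree near $X$.*

*Proof.* Part (a) is (8) with $\lambda=\ell_1-\frac12$.

If $X$ is blind to the root, then $\chi=0$ near $X$, by (8). Moreover $\rho(y_j-\ell a)\ge\ell-\langle a,y_j\rangle$, so
$$\psi\le\tfrac45\|y_j\|-\rho(y_j)<0.$$
The node just before the root is the last node of $F'$. By (a), blindness to it makes $\beta$ vanish near $X$. Now (2) gives (b).

For (c), use induction on $j$, and let $k=2^{j-1}$ be the number of the root.

- If $t<k$, apply (b) and the inductive hypothesis for $F'$.
- If $t=k$, then (2) holds near $X$, and it involves only nodes $1,\dots,k$.
- If $t>k$, the two choices share $F'$, $z'$ and $a$. Apply the inductive hypothesis to $F''$ and use (1). ∎

Number the $S(K-1)$ nodes of $f_S$ phase by phase. Let $z_s$ be the terminal point of phase $s$, and put $\xi_1=x$ and $\xi_{s+1}=(\xi_s-z_s)/\delta$. We say that $x$ is blind to a node of phase $s$ if $\xi_s$ is.

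**Lemma 5.** *Lemma 4(c) also holds for $f_S$, for $1\le t\le S(K-1)$. Moreover, if $t<SK/2$ and $x$ is blind to all nodes numbered $t$ or more, then*
$$f_S(x)-f_S^*\ge35K\delta^{2(S-1)}.$$
*If in addition $S=1$, then $\|\nabla f_1(x)\|\ge1$.*

*Proof.* For the first claim, suppose that node $t$ is in the first phase. Then $f_S=G$ near $x$ by Lemma 4(a), and Lemma 4(c) applies. If node $t$ is in a later phase, the two first phases coincide, and we apply induction on $S$ at $\xi_2$.

For the second claim, note that $t\le(S-1)(K-1)+K/2-1$. So $x$ is blind to the root of the last phase and to the node just before it. We show by induction on $S$ that this implies the bound.

If $S=1$, then $G\ge F=F'+\rho(y_J)\ge v_{J-1}$ at $x$, and (6) applies. If $S\ge2$ and $\|x-z\|\le1/4$, use (7) and induction. Otherwise $f_S(x)\ge v$ while $f_S^*\le v+\delta^2v$, so the gap is at least $35K\delta^2$.

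The last claim follows from Lemmas 4(a) and 2. ∎

*Proof of Theorem 3.* Choose all the directions $a_1,a_2,\dots$ independently and uniformly from $\{\pm m^{-1/2}\}^m$, and let $f=f_S$. Part 1 of the theorem is Lemma 3.

For part 2, fix the algorithm's random bits. Let $\mathcal E_t$ be the event that, in every round $s\le t$, all queried points are blind to all nodes numbered $s$ or more.

Consider two outcomes in $\mathcal E_{t-1}$ that agree on $a_1,\dots,a_{t-1}$. By Lemma 5 and induction on the round, they produce the same answers through round $t-1$. Hence, on $\mathcal E_{t-1}$, the queries of round $t$ coincide with $p$ points that are functions of $a_1,\dots,a_{t-1}$ alone.

Take one of these points and a node $i\ge t$. The register that decides blindness to node $i$ depends only on the point and on the terminal points of earlier phases. It is therefore independent of $a_i$. By Hoeffding's inequality, blindness fails with probability at most $e^{-m/50}$.

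There are at most $SK$ rounds, $p$ points per round, and $SK$ nodes. Thus $\mathcal E_{SK/2-1}$ fails with probability at most
$$pS^2K^2e^{-m/50}\le0.01.$$
On this event, Lemma 5 gives the stated bounds. ∎

## A Omitted Proof: Lemma 1(d)

The gradient of a counter is locally Lipschitz, and the counter is twice continuously differentiable outside a closed null set. It therefore suffices to bound the Hessian outside that set. Let $g_j$ and $H_j$ be the suprema of $\|\nabla D\|$ and $\|\nabla^2F\|$ over all counters of level $j$. Then $g_0=H_0=0$.

All constants below are independent of $j$ and $m$. The first two derivatives of $\beta$ and $\psi$ are bounded by $C$. We also have
$$\|\nabla\chi\|\le C/\ell_j,\qquad\|\nabla^2\chi\|\le C/\ell_j^2,$$
and, on $N$,
$$0\le E\le C2^j,\qquad\|\nabla E\|\le2g_{j-1}+C.$$

**The gradient.** By (1), $\|\nabla_xD\|\le g_{j-1}+C$. By (2) and (3), $\|\nabla_yD\|\le C+C2^j/\ell_j$. Hence $g_j\le g_{j-1}+C(4/3)^j$, and so $g_j\le C(4/3)^j$.

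**The Hessian off $N$.** We use (2). If $\|x-z'\|>1/2$, then $\beta$ vanishes nearby. So $F$ is a function of $x$ plus a function of $y$, and its Hessian is block diagonal, with norm at most $\max\{H_{j-1},C\}$. If $\|x-z'\|<1/2$, then $\nabla^2F'=4I$ by Lemma 1(b), and the whole Hessian has norm at most $C$.

**The Hessian on $N$.** The same two cases show that $\|\nabla^2(F'-6\beta)\|\le\max\{H_{j-1},C\}$. Each of $A$ and $B$ is a function of $x$ plus a function of $y$, so their Hessians obey this bound too. By (3),
$$\nabla^2F=(1-\chi)\nabla^2A+\chi\nabla^2B-E\nabla^2\chi-\nabla\chi\,\nabla E^{\mathsf T}-\nabla E\,\nabla\chi^{\mathsf T}.$$
The last three terms have total norm at most
$$\frac{C2^j}{\ell_j^2}+\frac{C(4/3)^j}{\ell_j}\le C(8/9)^j.$$

Combining the two regions gives
$$H_j\le\max\{H_{j-1},C\}+C(8/9)^j.$$
Since $\sum_j(8/9)^j$ converges, $H_j$ is bounded by an absolute constant. ∎
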